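\documentclass[11pt,a4paper]{article}
\usepackage[margin=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[theorem]
\newtheorem{problem}{Problem}[section]
\newenvironment{claimproof}{\noindent\textit{Proof of the claim.}}{\hfill$\lrcorner$\medskip}
\newcommand{\MWIS}{\textsc{MWIS}}
\newcommand{\w}{\mathsf{w}}
\newcommand{\Com}{\mathsf{Com}}
\newcommand{\Del}{\mathsf{Del}}
\newcommand{\best}{\mathsf{best}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}

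\title{Max Weight Independent Set in graphs excluding\\ a long claw and a complete multipartite graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a polynomial-time algorithm for \textsc{Max Weight Independent Set} in graphs that exclude, as induced subgraphs, a fixed forest of paths and subdivided claws and a fixed complete multipartite graph.
The case of two parts is a recent theorem of Chudnovsky and Rz\k{a}\.{z}ewski.
The case of one-vertex parts, that is, of bounded clique number, confirms a conjecture of Abrishami et al. It is new already for $P_t$-free graphs with $t\geq8$.
\end{abstract}

\tableofcontents

\section{Introduction}

In \textsc{Max Weight Independent Set} (\MWIS) we look for a heaviest set of pairwise nonadjacent vertices in a vertex-weighted graph.
We study this problem in \emph{$F$-free} graphs, those with no induced copy of a fixed graph $F$.
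Write $P_t$ for the $t$-vertex path, and $S_{t,t,t}$ for the \emph{long claw}, which consists of three paths of length $t$ sharing one end.
Let $\cF$ be the family of forests in which every component has at most three leaves.

For $F\notin\cF$ the problem is \textsf{NP}-hard~\cite{Alekseev}. For $F\in\cF$ it is conjectured to be polynomial-time solvable.
This is known for claw-free~\cite{Minty,Sbihi}, fork-free~\cite{LM}, $P_5$-free~\cite{LVV} and $P_6$-free graphs~\cite{GKPP}, and in a few other cases.
For general $F\in\cF$, the best algorithms take quasipolynomial time~\cite{GL,GLMPPR}.

More is known when a second graph is excluded.
Abrishami, Chudnovsky, Dibek, Pilipczuk, and Rz\k{a}\.{z}ewski~\cite{ACDPR} solved \MWIS{} in polynomial time, for every $F\in\cF$, in $F$-free graphs with no $K_{s,s}$ subgraph.
This restriction amounts to excluding both a clique and an induced biclique.
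Chudnovsky and Rz\k{a}\.{z}ewski~\cite{CR}, building on work of Hajebi and Spirkl~\cite{HS}, recently showed that excluding the induced biclique is enough.
Abrishami et al.\ had conjectured that excluding the clique is also enough.
This was open even for $F=P_t$, where the question goes back to~\cite{CKPRS} and was settled only for $t\leq7$~\cite{CCKPR}.

We prove a common generalization of the theorem of~\cite{CR} and of this conjecture.
Let $K_{s\times r}$ be the complete $r$-partite graph with all parts of size $s$.

\begin{theorem}\label{thm:main}
Let $F\in\cF$ and $s,r\geq1$ be fixed. Then \MWIS{} can be solved in polynomial time in $(F,K_{s\times r})$-free graphs.
\end{theorem}

The main theorem of~\cite{CR} is the case $r=2$. The case $s=1$ answers both problems listed at the end of that paper.

\begin{corollary}
For all fixed $F\in\cF$ and $r\geq1$, \MWIS{} can be solved in polynomial time in $(F,K_r)$-free graphs, and in particular in $(P_t,K_r)$-free graphs for every fixed $t$.
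\end{corollary}

Theorem~\ref{thm:main} does not settle the conjecture for all $F$-free graphs, because the degree of the polynomial grows with $s$ and $r$.

The algorithm of~\cite{CR} cuts the graph along sets of bounded independence number.
Such separators already fail to exist in $K_{n,n}$.
We use \emph{simple} sets instead: unions of a set of bounded independence number and boundedly many common neighborhoods of large independent sets.
A solution can meet a simple set in exponentially many ways, so we let the separators depend on the optimum solution $I$.
Namely, we analyze the graph $G^I$ in which the neighborhood of each vertex of $I$ is turned into a clique.
Although $G^I$ is unknown to the algorithm, each of its simple sets lies in a \emph{container} that has only boundedly many vertices of $I$ and comes from a precomputed family of polynomial size.

The main difficulty is that separators accumulate as the graph is cut repeatedly, and we must be able to forget old ones.
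We describe the boundary of the current piece by a single set $Q$: every boundary vertex belongs to $Q$ or has many independent neighbors in $Q$.
We show that this keeps the boundary simple as long as $\alpha(Q)$ is bounded, and that boundedly many further cuts bring $\alpha(Q)$ back down.

Several ingredients come from earlier work.
Lemmas~\ref{lem:packing} and~\ref{lem:separation} are analogues of results of Hajebi and Spirkl~\cite{HS} on $K_{s,s}$-free graphs.
We derive them from linear programming duality and the double sampling argument for $\eps$-nets~\cite{HW}; a similar combination was used in~\cite{BLT} to separate cliques from independent sets.
The way we turn dominated separators into simple ones, and our treatment of interfaces in extended strip decompositions, are adapted from~\cite{HS,CR}.
Splitting a maximum independent set of the boundary is also used in~\cite{CR}.
Containers were introduced to this area in~\cite{ACPRT}.

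\section{Preliminaries}

\paragraph{Weights.}
Weights $\w(v)$ are nonnegative reals, and arithmetic and comparisons have unit cost.
To break ties, we replace the weight of the $i$-th vertex $v_i$ by the pair $(\w(v_i),2^i)$. Pairs are added coordinatewise and compared lexicographically.
Our only weighted subroutine, Edmonds' matching algorithm~\cite{Edmonds}, works with such weights.
So we assume that weights are positive and that distinct vertex sets have distinct weights.

\paragraph{Graph theory.}
We write $N(X)$ and $N[X]$ for the open and closed neighborhood of a vertex set $X$, and $\alpha(X)$ for the independence number of the subgraph it induces.
The set of vertices adjacent to all vertices of $X$ is $\Com(X)$.
A subscript names the graph when needed.
Two disjoint sets are \emph{complete} (\emph{anticomplete}) if all (no) edges between them are present.
A \emph{$b$-system} is a family of nonempty vertex sets of size at most $b$, and a \emph{hitting set} for it is a set meeting all its members.

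Every forest in $\cF$ is an induced subgraph of $dS_{t,t,t}$, the disjoint union of $d$ long claws, for some $d\geq1$ and $t\geq2$.
From now on,
\[
F=dS_{t,t,t},\qquad g=|V(F)|,
\]
and $\cG(s,r)$ is the class of $(F,K_{s\times r})$-free graphs.
Unless stated otherwise, $r\geq2$.
\emph{All constants may depend on $d,t,s,r$.}

Every subdivision of $F$ contains an induced copy of $F$, and $F$ is a subgraph of $K_{g,g}$.
Hence an $F$-free graph has no induced \emph{proper subdivision} of $K_{g,g}$, that is, one in which every edge is subdivided at least once.

\paragraph{Ramsey-type results.}
We use Ramsey's theorem in its multicolor, bipartite and product forms~\cite{GRS}.
The product form says that, for $n'$ large in terms of $n$ and $c$, every $c$-coloring of $\binom{[n']}2\times\binom{[n']}2$ is constant on $\binom X2\times\binom Y2$ for some $n$-element sets $X,Y$.
We also need the following three results.

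\begin{theorem}[Erd\H{o}s~\cite{Erdos}]\label{thm:erdos}
Let $\delta>0$ and let $M$ be large in terms of $\delta,s,r$. Every subset of $[M]^r$ of size at least $\delta M^r$ contains a product of $r$ sets of size $s$.
\end{theorem}

\begin{theorem}[Scott~\cite{Scott}]\label{thm:scott}
For every tree $T$ and integer $n$, the $K_n$-free graphs with no induced subdivision of $T$ have bounded chromatic number.
\end{theorem}

Taking a tree with $F$ as an induced subgraph, we see that $(F,K_n)$-free graphs have bounded chromatic number.

A family $\mathcal H\subseteq\{0,1,*\}^p$ \emph{shatters} a set of coordinates if every $0/1$-vector on these coordinates is the restriction of a member of $\mathcal H$.

\begin{theorem}[Alon, Hanneke, Holzman, and Moran~\cite{AHHM}]\label{thm:partial}
If $\mathcal H\subseteq\{0,1,*\}^p$ shatters no set of size $\Delta$, then there are $p^{O(\Delta\log p)}$ vectors in $\{0,1\}^p$ such that each member of $\mathcal H$ agrees with one of them on all coordinates where it is not $*$.
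\end{theorem}

\paragraph{Extended strip decompositions.}
An \emph{extended strip decomposition} $(H,\eta)$ of $G$ consists of a simple graph $H$ and a partition of $V(G)$ into possibly empty \emph{atoms} $\eta(x)$, $\eta(xy)$, $\eta(xyz)$, indexed by the vertices, edges and triangles of $H$.
Each edge $xy$ also has two \emph{interfaces} $\eta(xy,x),\eta(xy,y)\subseteq\eta(xy)$, which are \emph{at} $x$ and \emph{at} $y$, respectively.
Interfaces of distinct edges at the same vertex are complete to each other.
Every other edge of $G$ between distinct atoms joins $\eta(x)$ to $\eta(xy,x)$, or $\eta(xyz)$ to $\eta(xy,x)\cap\eta(xy,y)$, for some $x,y,z$.
The \emph{particles} are the sets
\begin{gather*}
A_x=\eta(x),\qquad A_{xyz}=\eta(xyz),\qquad A_{xy}^{\perp}=\eta(xy)\setminus(\eta(xy,x)\cup\eta(xy,y)),\\
A_{xy}^{x}=\eta(x)\cup(\eta(xy)\setminus\eta(xy,y)),\qquad
A_{xy}^{xy}=\eta(x)\cup\eta(y)\cup\eta(xy)\cup\bigcup_{z}\eta(xyz).
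\end{gather*}
Intersecting all atoms and interfaces with a set $C$ gives a decomposition of $G[C]$, the \emph{restriction} to $C$.

\begin{theorem}[Bourneuf, Masa\v{r}\'ikov\'a, Nadara, and Pilipczuk~\cite{BMNP}]\label{thm:BMNP}
Given an $S_{t,t,t}$-free graph $G$ and $J\subseteq V(G)$, one can find in polynomial time a set $S$ of at most $3t+11$ vertices and an extended strip decomposition of $G-N[S]$ in which every particle has at most $|J|/2$ vertices of $J$.
\end{theorem}

In a \emph{selection}, every vertex $x$ of $H$ selects at most one incident edge.
Let $\Del(x)$ be the union of the interfaces at $x$ of the edges not selected by $x$.
The following particles are \emph{active}:
\begin{itemize}[nosep]
\item $A_{xy}^{xy}$, $A_{xy}^x$ or $A_{xy}^\perp$, according as $xy$ is selected by both ends, by $x$ only, or by neither end;
\item $A_x$, if $x$ selects nothing;
\item $A_{xyz}$, if no edge of the triangle is selected by both ends.
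\end{itemize}
The next lemma is essentially the reduction to matchings from~\cite{CPPT}.

\begin{lemma}\label{lem:selection}
For every selection, the active particles are pairwise anticomplete and partition $V(G)\setminus\bigcup_x\Del(x)$.
The neighborhood of each of them is covered by at most three sets $\Del(x)$.
Given a value for every particle, a selection maximizing the total value of the active particles can be found in polynomial time.
\end{lemma}
\begin{proof}
The partition property follows from the definitions, as a triangle has at most one edge selected by both ends.
Consider an edge of $G$ between distinct atoms, with no end in $\bigcup_x\Del(x)$.
It cannot join two interfaces at one vertex.
If it joins $\eta(x)$ to $\eta(xy,x)$, then $x$ selects $xy$.
If it joins $\eta(xyz)$ to $\eta(xy)$, then both ends select $xy$.
So the edge lies inside one active particle.
By the same case analysis, the neighbors of an active particle lie in the sets $\Del(x)$, where $x$ ranges over the vertices in its subscript.

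For every edge $xy$, add to $H$ a new vertex $v_{xy}$ adjacent to $x$ and $y$.
Selections correspond to matchings of this graph: $xy$ stands for selection by both ends, and $xv_{xy}$ for selection by $x$ only.
Compared with the empty selection, each matching edge activates one particle and deactivates several.
Distinct edges of a matching deactivate distinct particles.
Weight each edge by the resulting change in value, and find a maximum-weight matching.
\end{proof}

\section{Auxiliary tools}

In this section $\Gamma$ is an arbitrary graph in $\cG(s,r)$, and $V=V(\Gamma)$.
For $Q\subseteq V$, let
\[
\Lambda_m(Q)=\{v\in V\mid \alpha(N(v)\cap Q)\geq m\}.
\]
A set $X$ is \emph{$(k,m)$-simple}, with \emph{anchor set} $A$, if $|A|\leq k$ and $\alpha(X\setminus\Lambda_m(A))\leq k$.
This property is preserved by taking subsets of $X$, by decreasing $m$, and by passing from an induced subgraph to the whole graph.
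The union of a $(k,m)$-simple set and a $(k',m)$-simple set is $(k+k',m)$-simple.
Our inductions on the number of parts rest on the following observation, valid for $\ell\geq2$:
\begin{equation}\label{eq:rank}
\parbox{0.85\linewidth}{if $\Gamma[Q]$ is $K_{s\times\ell}$-free and $A\subseteq Q$, then $Q\cap\Lambda_s(A)$ is the union of at most $|A|^s$ sets, each inducing a $K_{s\times(\ell-1)}$-free graph.}
\end{equation}
These are the sets $Q\cap\Com(A')$, for independent $s$-element sets $A'\subseteq A$.

\subsection{Simple hitting sets}

\begin{lemma}\label{lem:transversal}
Let $M$ be large in terms of $p$ and $\delta>0$, and let $A_1,\ldots,A_p$ be independent sets of size $M$.
Pick $a_i\in A_i$ uniformly and independently.
With probability at least $1-\delta$, the vertices $a_i$ are distinct and induce a $K_r$-free graph.
\end{lemma}
\begin{proof}
Two of the vertices coincide with probability at most $p^2/M$.
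Suppose that some fixed $r$ of them form a $K_r$ with probability at least $\delta/(2p^r)$.
Theorem~\ref{thm:erdos} gives pairwise complete $s$-element subsets of the corresponding sets $A_i$, and these induce $K_{s\times r}$.
This is impossible, so a union bound finishes the proof.
\end{proof}

Let $R\subseteq V$. A probability distribution on a $b$-system is \emph{$(\eps,M,R)$-diffuse} if a random member meets each of the following sets with probability at most $\eps$:
\begin{enumerate}[label=(D\arabic*),nosep]
\item every set $T$ with $\alpha(T)\leq1/\eps$;
\item every set $\Com(A)$, where $A\subseteq R$ is independent and $|A|=M$.
\end{enumerate}
When $b=1$, we identify members with vertices.

\begin{lemma}\label{lem:diffuse}
Let $0<\eps<1$ be small in terms of $b,M,p$ and $\delta>0$.
The following hold for $(\eps,M,R)$-diffuse distributions on $b$-systems.
\begin{enumerate}[label=(\arabic*),nosep]
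\item If $S$ is a random member, then $\{u\in R\mid\Pr[u\in N(S)]\geq\delta\}$ has independence number less than $\lceil2bM/\delta\rceil$.
\item If $R=V$, then independent samples $S,S'$ from two such distributions are anticomplete with probability at least $1-\delta$.
\item If $b=1$, then $p$ independent samples are distinct and induce a $K_r$-free graph with probability at least $1-\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose that the set contains an independent set $A$ of size $c=\lceil2bM/\delta\rceil$.
The expectation of $|N(S)\cap A|$ is at least $\delta c$.
So with probability at least $\delta/2$ we have $|N(S)\cap A|\geq\delta c/2\geq bM$, and then some vertex of $S$ has $M$ neighbors in $A$.
By (D2), this has probability at most $\binom cM\eps$, a contradiction.

(2) Let $Z$ be the set in (1), defined for $S$ with $\delta/(2b)$ in place of $\delta$.
By (D1), $S'$ meets $Z$ with probability at most $\eps$.
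Each vertex outside $Z$ lies in $N[S]$ with probability at most $\delta/(2b)+\eps$.
So the failure probability is at most $\delta/2+(b+1)\eps\leq\delta$.

(3) Take $M'$ from Lemma~\ref{lem:transversal} for $p$ and $\delta/2$.
As long as the support of the distribution contains an independent set of size $M'$, subtract the largest possible multiple of the uniform distribution on this set.
By (D1), the remainder has mass at most $\eps$.
Thus, except with probability $p\eps$, the samples are generated as in Lemma~\ref{lem:transversal}.
\end{proof}

Diffuse distributions are the only obstruction to simple hitting sets.
It will be important that $M$ below does not depend on $\eps$.

\begin{lemma}\label{lem:duality}
For every $m$ there is $M\geq m$ such that for all $b$ and $\eps>0$ there is $k$ with the following property.
For every $R\subseteq V$, every $b$-system $\cS$ has a $(k,m)$-simple hitting set with anchors in $R$, or carries an $(\eps,M,R)$-diffuse distribution.
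\end{lemma}
\begin{proof}
We first choose $\Delta$ so that no $(F,K_r)$-free graph has distinct vertices $a_1,\ldots,a_\Delta$ and $x_{ij}$ (for $1\leq i<j\leq\Delta$) such that $x_{ij}$ is adjacent to $a_l$ exactly when $l\in\{i,j\}$.
To see that a large $\Delta$ works, pass to a large independent set of vertices $a_i$, and split their indices into a first half (rows) and a second half (columns).
By the product Ramsey theorem, there are $\max\{g,r\}$ rows and as many columns on which the adjacencies among $x_{ij},x_{ij'},x_{i'j},x_{i'j'}$ are the same for all rows $i<i'$ and columns $j<j'$.
Any edge among these four vertices would give a $K_r$ along a row, a column or a diagonal.
So there is none, and we get an induced proper subdivision of $K_{g,g}$, a contradiction.

Choose $M>2m\Delta^3$ large enough for Lemma~\ref{lem:transversal} with $p=\Delta^2$ and $\delta=1/2$.
Consider any sequence $A_1,A_2,\ldots$ of finitely many independent sets of size $M$.
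The \emph{pattern} of a vertex $v$ has, at coordinate $i$, the value $1$ if $v\in\Com(A_i)$, the value $0$ if $v$ has fewer than $m$ neighbors in $A_i$, and $*$ otherwise.
Call $v$ \emph{thick} if it belongs to an independent set of size $M$ whose vertices all have the same neighbors in $\bigcup_iA_i$.

\begin{claim}\label{clm:shatter}
The patterns of thick vertices shatter no set of $\Delta$ coordinates.
\end{claim}
\begin{claimproof}
Suppose that they shatter $[\Delta]$.
For $i<j$ there is an independent set $B_{ij}$ of size $M$ whose vertices have value $1$ at $i,j$ and value $0$ on the rest of $[\Delta]$.
Pick $a_i\in A_i$ and $x_{ij}\in B_{ij}$ at random.
With probability at least $1/2$ these vertices are distinct and induce a $K_r$-free graph.
The probability that some $x_{ij}$ is adjacent to some $a_l$ with $l\notin\{i,j\}$ is at most $\Delta^3m/M<1/2$.
This contradicts the choice of $\Delta$.
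\end{claimproof}

Assume that $\cS$ is nonempty and carries no diffuse distribution.
By the minimax theorem, there is a random set, always of type (D1) or (D2), that meets each member of $\cS$ with probability at least $\eps$.
Put $\gamma=\eps/(2b)$.
For $i\in\{1,2\}$, let $X_i$ consist of the vertices $v$ such that, with probability at least $\gamma$, the random set is of type (D$i$) and contains $v$.
Then $X_1\cup X_2$ hits $\cS$, and $\alpha(X_1)\leq1/(\eps\gamma)$.

It remains to show that $X_2$ is simple, and we may assume that it is nonempty.
Conditioning on the type gives a random independent $M$-element set $A\subseteq R$ such that $\Pr[v\in\Com(A)]\geq\gamma$ for all $v\in X_2$.
Let $p$ be large in terms of $\gamma$ and $\Delta$, and let $k'=4M2^{2pM}$.
It suffices to find $p$ outcomes $A_1,\ldots,A_p$ with $\alpha(X_2\setminus\Lambda_m(A_1\cup\dots\cup A_p))<k'$.

Suppose that there are none, and draw independent samples $A_1,\ldots,A_{2p}$.
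Given the first $p$ of them, fix an independent set $B\subseteq X_2\setminus\Lambda_m(A_1\cup\dots\cup A_p)$ of size $k'$.
By Chebyshev's inequality, the pattern of each $v\in B$ has at least $\gamma p/2$ ones with probability at least $1/2$.
So with probability at least $1/3$ this holds for at least a quarter of $B$, and then $M$ of these vertices have the same neighbors in $\bigcup_iA_i$.
Hence, with probability at least $1/3$, some thick vertex has a pattern that is $0$ on $[p]$ and has at least $\gamma p/2$ ones.

We now bound this probability from above.
Swapping $A_i$ with $A_{p+i}$ with probability $1/2$, independently for each $i\in[p]$, does not change the distribution of the sequence.
Fix the sequence before the swaps.
The swaps preserve thickness and only permute the coordinates of patterns.
By Claim~\ref{clm:shatter} and Theorem~\ref{thm:partial}, the patterns of thick vertices extend to $2^{O(\Delta\log^2p)}$ binary vectors.
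A binary vector with at least $\gamma p/2$ ones becomes $0$ on $[p]$ with probability at most $2^{-\gamma p/2}$.
Thus $1/3\leq2^{O(\Delta\log^2p)-\gamma p/2}$, which is false for large $p$.
\end{proof}

Lemma~\ref{lem:duality} with $R=V$ and Lemma~\ref{lem:diffuse}(2) immediately give the following.

\begin{lemma}\label{lem:packing}
For all $b,m,q$ there is $k$ such that every $b$-system has a $(k,m)$-simple hitting set or has $q$ pairwise anticomplete members.
\end{lemma}

\begin{lemma}\label{lem:separation}
For all $b,m$ there are $q,k$ such that the following holds if $\Gamma$ is $S_{t,t,t}$-free.
Among any $q$ pairwise anticomplete nonempty sets of size at most $b$ there are two, $S$ and $S'$, and there is a $(k,m)$-simple set $Y$ disjoint from both, such that no component of $\Gamma-Y$ meets both $S$ and $S'$.
\end{lemma}
\begin{proof}
Take $M$ from Lemma~\ref{lem:duality} for $m$, and let $p=g^3tm+1$.
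Choose $q$ large in terms of $p$ and $b$, and choose $\eps$ small in terms of $p$ and $M$.
In this proof, ``simple'' means $(k',m)$-simple for some constant $k'$.

Let $S_1,\ldots,S_q$ be the given sets, let $U$ be their union, and put $W=V\setminus(U\cup\Lambda_m(U))$.
The set $V\setminus W$ is simple, and every vertex of $W$ has neighbors in fewer than $m$ of the sets $S_i$.
For $u\in U$, let $\mathcal L_u$ consist of the sets $\{v_1,\ldots,v_t\}\subseteq W$ such that $uv_1\ldots v_t$ is an induced path.
Three pairwise anticomplete members would give an induced $S_{t,t,t}$, so $\mathcal L_u$ has a simple hitting set by Lemma~\ref{lem:packing}.
For $u,u'$ in distinct sets $S_i$, let $\cP_{uu'}$ consist of those interiors of induced $u$--$u'$ paths that lie in $W$ and have at most $t$ vertices.

Suppose that, for some $i\neq j$, no system $\cP_{uu'}$ with $u\in S_i$ and $u'\in S_j$ carries an $(\eps,M,V)$-diffuse distribution.
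Then all these systems have simple hitting sets.
Take the union of these sets, of the hitting sets for $\mathcal L_u$ with $u\in S_i$, and of $V\setminus W$. Remove $S_i\cup S_j$ from it, and call the result $Y$.
The interior of a shortest $S_i$--$S_j$ path in $\Gamma-Y$ would belong to some $\cP_{uu'}$ or begin with a member of some $\mathcal L_u$.
So no such path exists, and $Y$ is as required.

Otherwise, number the vertices of each $S_i$, and color every pair $i<j$ by the numbers of two vertices whose system carries a diffuse distribution.
Ramsey's theorem gives vertices $u_1,\ldots,u_p,u_1',\ldots,u_p'$, from distinct sets $S_i$, such that every $\cP_{u_iu_j'}$ carries one.
By Lemma~\ref{lem:diffuse}(2), we can choose pairwise anticomplete sets $P_{ij}\in\cP_{u_iu_j'}$.
At most $tm$ of our $2p$ vertices have a neighbor in any given $P_{ij}$.
Pick $g$ of the vertices $u_i$ and $g$ of the vertices $u_j'$ at random.
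The probability that, for some picked $u_i$ and $u_j'$, a third picked vertex has a neighbor in $P_{ij}$ is at most $g^2\cdot tm\cdot g/p<1$.
So $\Gamma$ has an induced proper subdivision of $K_{g,g}$, a contradiction.
\end{proof}

\subsection{Vertices with many independent neighbors in a set}

The next lemma lets us replace an arbitrarily large set $Q$ of anchors by a bounded one.

\begin{lemma}\label{lem:heavy}
For every $m$ there is $L_0=L_0(m)$ such that for every $\theta>0$ there is $k$ with the following property.
If $Q\subseteq V$ and $L\geq\max\{L_0,\theta\alpha(Q)\}$ is an integer, then $\Lambda_L(Q)$ is $(k,m)$-simple with anchors in $Q$.
\end{lemma}
\begin{proof}
An \emph{$n$-grid} consists of an independent set $\{v_1,\ldots,v_n\}$ and distinct vertices $u_{ij}$, for $i,j\in[n]$, with three properties:
each row $\{u_{ij}\mid j\in[n]\}$ is independent, each column $\{u_{ij}\mid i\in[n]\}$ is a clique, and $v_{i'}$ is adjacent to $u_{ij}$ exactly when $i=i'$.

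\begin{claim}
There is a constant $n$ such that $\Gamma$ has no $n$-grid.
\end{claim}
\begin{claimproof}
Otherwise, the product Ramsey theorem gives a large grid in which, for $i<i'$ and $j\neq j'$, the adjacency of $u_{ij}$ and $u_{i'j'}$ depends only on whether $j<j'$.
If they are adjacent for $j<j'$, then taking the $i$-th block of $s$ consecutive columns in row $i$, for each $i\in[r]$, gives an induced $K_{s\times r}$.
The case $j>j'$ is symmetric.
So distinct columns are anticomplete.
Give each pair $i\leq g<i'\leq2g$ its own column $j$.
The paths $v_iu_{ij}u_{i'j}v_{i'}$ form an induced proper subdivision of $K_{g,g}$, a contradiction.
\end{claimproof}

Fix this $n$, take $M$ from Lemma~\ref{lem:duality} for $m$, and put $L_0=n+2M$.
Let $\chi$ bound the chromatic number of $(F,K_n)$-free graphs, and let $p_1=\max\{n,\lceil4\chi/\theta\rceil\}$.
Choose $p$ so that every $K_r$-free graph on $p$ vertices has an independent set of size $p_1$. Put
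\[
\delta=\frac1{100p^2},\qquad L_1=\max\Bigl\{4\lceil2M/\delta\rceil,\ 4n^2\tbinom{p_1}n\Bigr\}.
\]
Let $\eps$ be small in terms of these constants.
By Lemma~\ref{lem:duality}, it suffices to show that there is no $(\eps,M,Q)$-diffuse distribution on the vertices of $\Lambda_L(Q)$.
Suppose that there is one; we will find an $n$-grid.
For each $v\in\Lambda_L(Q)$, fix an independent set $J_v\subseteq N(v)\cap Q$ of size $L$.

\emph{Case 1: $L\geq L_1$.}
Let $Z$ be the set from Lemma~\ref{lem:diffuse}(1). Then $|J_v\cap Z|\leq L/4$ for every $v$.
Sample $v_1,\ldots,v_p$ independently.
The expected number of triples $(i,j,u)$ with $i\neq j$ and $u\in(J_{v_i}\setminus Z)\cap N(v_j)$ is at most $p^2\delta L=L/100$.
So with positive probability there are at most $L/4$ such triples, while the samples are distinct and induce a $K_r$-free graph.
After renumbering, $\{v_1,\ldots,v_{p_1}\}$ is independent, and there are sets $J_i\subseteq J_{v_i}$ of size at least $L/2$ that are anticomplete to all $v_j$ with $j\neq i$.
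In particular, the sets $J_1,\ldots,J_{p_1}$ are disjoint.

Take a maximal family of disjoint $n$-cliques in $J_1\cup\dots\cup J_{p_1}$.
At most $\chi\alpha(Q)\leq\chi L/\theta\leq p_1L/4$ vertices are left uncovered.
So the family has at least $p_1L/(4n)\geq n\binom{p_1}n$ cliques.
Each of them meets exactly $n$ sets $J_i$, so some $n$ cliques meet the same sets.
They are the columns of an $n$-grid.

\emph{Case 2: $L<L_1$.}
Now $\alpha(Q)<L_1/\theta$.
Sample $v_1,\ldots,v_{p'}$ independently, where $p'$ is large in terms of $L_1$ and $\theta$, and $\eps$ is also small in terms of $p'$.
By Lemma~\ref{lem:diffuse}(3) and (D2), with positive probability the samples are distinct, they induce a $K_r$-free graph, and each $v_{i'}$ has fewer than $M$ neighbors in each $J_{v_i}$ with $i\neq i'$.

Write $J_{v_i}=\{u_{i1},\ldots,u_{iL}\}$.
By Ramsey's theorem, pass to more than $\max\{n,r,L_1/\theta\}$ indices such that the adjacencies between the tuples $(v_i,u_{i1},\ldots,u_{iL})$ and $(v_{i'},u_{i'1},\ldots,u_{i'L})$ are the same for all $i<i'$.
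The remaining vertices $v_i$ are then pairwise nonadjacent.
For all but at most $2M$ values of $j$, no $u_{ij}$ is adjacent to a vertex $v_{i'}$ with $i'\neq i$.
For such $j$ the vertices $u_{ij}$ are distinct, and they form a clique because there are more than $\alpha(Q)$ of them.
As $L\geq n+2M$, we obtain an $n$-grid.
\end{proof}

\subsection{Keeping boundaries simple}

We now show that, if we can always cut once more, then we can cut indefinitely while keeping the boundary simple.
We will use this twice, so we state it abstractly.

Fix positive integers $m_0\leq m\leq M$ and $k_0,\kappa$, and a function $f\colon\mathbb N\to\mathbb N$.
A family $\cR$ of subsets of $V$ is \emph{shrinkable} if the following holds.
Suppose that $D\in\cR$ and $N(D)$ is $(\kappa,m_0)$-simple, that $J\subseteq V$ has size at most $\kappa$, and that $W$ is $(k,M)$-simple with anchor set $A$, where $1\leq k\leq\kappa$.
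Then there is $B\subseteq V$ such that:
\begin{enumerate}[label=(S\arabic*),nosep]
\item $D\cap B\in\cR$ and $D\not\subseteq B$;
\item $|B\cap J|\leq|J|/2$;
\item $\alpha(N(B)\setminus\Lambda_m(A\cup A'))\leq f(k)$ for some $A'\subseteq V\setminus W$ with $|A'|\leq k_0$.
\end{enumerate}
The point of (S3) is that the new anchors avoid $W$ and that their number does not depend on $k$.

\begin{lemma}\label{lem:forget}
For every $m_0$ there is $m\geq m_0$ such that for all $M\geq m$, $k_0$ and $f$ there is $\kappa$ for which no shrinkable family contains $V$.
\end{lemma}
\begin{proof}
Let $m=\max\{m_0,s,L_0(m_0)\}$, and let $\cR$ be shrinkable for some $\kappa$.
We repeatedly use the inclusions
\begin{equation}\label{eq:cap}
N(B\cap B')\subseteq N(B)\cup N(B'),\qquad N[B\cap B']\subseteq N[B]\cap N[B'].
\end{equation}

\begin{claim}\label{clm:reduce}
For all $\ell\in[r]$ and $\theta>0$ there is a positive integer $c$, independent of $\kappa$, such that the following holds when $\kappa\geq c$.
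Let $D\in\cR$ with $N(D)$ being $(\kappa-c,m_0)$-simple, and let $Q$ induce a $K_{s\times\ell}$-free graph with $\alpha(Q)\leq h\leq\kappa$.
Then there is $B$ satisfying (S1) such that $N(B)$ is $(c,m)$-simple and $\alpha(Q\cap N[B])\leq\theta h+c$.
\end{claim}
\begin{claimproof}
We use induction on $\ell$. Here $O(1)$ denotes a constant independent of $h$ and $\kappa$.
By~\eqref{eq:cap}, we may make $O(1)$ consecutive applications of shrinkability or of known cases of the claim.
Each application replaces $D$ by its intersection with the new set, and in the end $B$ is the intersection of all these sets.
Taking $c$ large enough ensures that all intermediate boundaries are $(\kappa,m_0)$-simple and that $N(B)$ is $(c,m)$-simple.

If $\ell=1$, then $\alpha(Q)<s$, and we apply shrinkability once with $J=W=\emptyset$.
Let $\ell\geq2$.
It suffices to treat $\theta=3/4$, because we can iterate with $Q\cap N[B]$ in place of $Q$.

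Put $L=L_0(M)+\lceil h/(16k_0)\rceil$ and $W=\Lambda_L(Q)$.
By Lemma~\ref{lem:heavy}, $W$ is $(k,M)$-simple with an anchor set $A\subseteq Q$, where $k=O(1)$.
Let $Q_0=Q\setminus\Lambda_m(A)$, and let $J$ be a maximum independent subset of $Q_0$.
Shrinkability gives sets $B_0$ and $A'$.
Every vertex of $Q_0\cap\Lambda_m(A\cup A')$ has a neighbor in $A'$.
Every $a\in A'$ lies outside $W$, so $\alpha(N(a)\cap Q)<L$. Hence
\[
\beta:=\alpha(Q_0\cap N(B_0))\leq f(k)+k_0L\leq h/16+O(1).
\]
An independent subset of $Q_0\cap B_0$ stays independent when we add $J\setminus N[B_0]$ to it.
By the maximality of $J$ and (S2),
\[
\alpha(Q_0\cap B_0)\leq|J\cap N[B_0]|\leq h/2+\beta.
\]
Thus $\alpha(Q_0\cap N[B_0])\leq5h/8+O(1)$.

By~\eqref{eq:rank}, $Q\setminus Q_0$ is covered by at most $k^s$ subsets of $Q$ that induce $K_{s\times(\ell-1)}$-free graphs.
Apply the induction hypothesis to each of them in turn, with $\theta=1/(8k^s)$.
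The intersection $B$ of $B_0$ and the resulting sets satisfies $\alpha(Q\cap N[B])\leq5h/8+h/8+O(1)$.
\end{claimproof}

Take $c$ from the claim for $\ell=r$ and $\theta=1/2$, and put $h=6c$.
As $m\geq L_0(m_0)$, Lemma~\ref{lem:heavy} with $\theta=m/h$ gives $k_1$ such that $\Lambda_m(Q)$ is $(k_1,m_0)$-simple whenever $\alpha(Q)\leq h$.
Set $\kappa=k_1+h+c$.

Suppose that $V\in\cR$.
Then there is an inclusion-minimal $D\in\cR$ such that $N(D)\subseteq Q\cup\Lambda_m(Q)$ for some $Q$ with $\alpha(Q)\leq h$.
The set $N(D)$ is $(\kappa-c,m_0)$-simple, so Claim~\ref{clm:reduce} gives a set $B$.
Let $A_B$ be the anchor set of $N(B)$, and put
\[
Q'=(Q\cap N[B])\cup A_B\cup(N(B)\setminus\Lambda_m(A_B)).
\]
Then $\alpha(Q')\leq h/2+3c=h$.
Every vertex of $N(D\cap B)$ lies in $N(B)$ or in $B\cap N(D)$.
In the second case, the vertex and all its neighbors lie in $N[B]$.
So in both cases it belongs to $Q'\cup\Lambda_m(Q')$.
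By (S1), this contradicts the minimality of $D$.
\end{proof}

\section{Containers}

\subsection{Sets of small independence number}

\begin{lemma}\label{lem:degenerate}
There is a constant $k$ such that every nonempty $G\in\cG(s,r)$ has a vertex $v$ for which $N[v]$ is $(k,s)$-simple.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:packing}, some $(k',s)$-simple set $X$, with $k'$ constant, meets all induced copies of $S_{t,t,t}$.
If $X=V(G)$, we are done. Otherwise it suffices to find $v$ in $G-X$.
So assume that $G$ is $S_{t,t,t}$-free.

Take $m$ from Lemma~\ref{lem:forget} for $m_0=s$, and take $q,k_0$ from Lemma~\ref{lem:separation} for $b=1$ and $m$.
Let $M=m$ and $f(k)=k+k_0$, and take $\kappa$ from Lemma~\ref{lem:forget}.
Suppose that no closed neighborhood of a vertex is $(2\kappa+q,s)$-simple.
We show that the family of all nonempty vertex sets is shrinkable, contrary to Lemma~\ref{lem:forget}.

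Consider $D,J,W$ as in the definition.
We have $\alpha(D\setminus W)\geq q$, as otherwise $N[D]$ would be $(2\kappa+q,s)$-simple.
By Lemma~\ref{lem:separation} in $G-W$, two vertices of $D$ lie in distinct components of $G-W-Y$, where $Y$ is $(k_0,m)$-simple with anchors outside $W$.
One of these two components contains at most half of $J$, and it satisfies (S1)--(S3).
\end{proof}

\begin{lemma}\label{lem:cover}
For every $k$ there are a constant $c$ and a polynomial-time algorithm that, given $G\in\cG(s,r)$, lists a family $\cU$ of sets of independence number at most $c$ such that every set $T$ with $\alpha(T)\leq k$ is contained in a member of $\cU$.
\end{lemma}
\begin{proof}
We use induction on $r$, starting from $r=1$, where we take $\cU=\{V(G)\}$.
Let $r\geq2$, and let $k'$ be the constant from Lemma~\ref{lem:degenerate}.
That lemma gives an ordering $v_1,\ldots,v_n$ in which every set $N_i=N[v_i]\cap\{v_i,\ldots,v_n\}$ is $(k',s)$-simple.
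The ordering and the anchor sets can be found by exhaustive search in polynomial time.

By~\eqref{eq:rank}, each $N_i$ is covered by a set $T_i$ with $\alpha(T_i)\leq k'$ and by at most $(k')^s$ sets inducing $K_{s\times(r-1)}$-free graphs.
Apply the induction hypothesis to all these graphs.
Let $\cU$ consist of the unions of at most $k((k')^s+1)$ sets, each being some $T_i$ or a member of one of the resulting families.

Given $T$, choose an independent subset of $T$ greedily along the ordering.
The sets $N_i$ of the at most $k$ chosen vertices cover $T$.
Hence $T$ is contained in a member of $\cU$.
\end{proof}

\subsection{Completing the neighborhoods of a solution}

Let $G\in\cG(s,r)$ and let $I$ be an independent set in $G$.
The graph $\Gamma=G^I$ is obtained from $G$ by making $N_G(z)$ a clique for every $z\in I$.
No new edge has an end in $I$.
In the rest of the paper, simple sets and $\Lambda_m$ refer to $\Gamma$ unless another graph is named.

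\begin{lemma}\label{lem:completion}
There is a constant $s'$ such that $\Gamma\in\cG(s',r)$.
Moreover, no two independent sets of $\Gamma$ of size $g$ are complete in $\Gamma$ and anticomplete in $G$.
\end{lemma}
\begin{proof}
Consider a triangle-free induced subgraph $T$ of $\Gamma$.
For each new edge of $T$, choose a common neighbor in $I$ of its ends.
As $T$ has no triangle, this vertex lies outside $T$ and has no other neighbor in $T$.
So $G$ has an induced subgraph obtained from $T$ by subdividing every new edge once.
Taking $T=F$ shows that $\Gamma$ is $F$-free, and taking $T=K_{g,g}$ proves the second assertion.

Suppose that $\Gamma$ has an induced $K_{s'\times r}$ with $s'$ large.
Apply the bipartite Ramsey theorem to each pair of parts in turn.
This gives parts of size $\max\{s,g\}$, any two of which are complete or anticomplete in $G$.
The second option has just been excluded, so $G$ has an induced $K_{s\times r}$, a contradiction.
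\end{proof}

\begin{lemma}\label{lem:dominate}
For every $k$ there is $k'$ such that, for every $T$ with $\alpha_\Gamma(T)\leq k$, there is $Z\subseteq I$ with $|Z|\leq k'$ and $\alpha_G(T\setminus N_G[Z])\leq k'$.
\end{lemma}
\begin{proof}
Since $|T\cap I|\leq k$, we may assume that $T\cap I=\emptyset$.
Take $M$ from Lemma~\ref{lem:duality} for $m=1$ and the class $\cG(s,r+1)$.
Form $G^*$ from $G$ by replacing each $z\in I$ with $M$ pairwise nonadjacent copies, and let $R$ be the set of all copies.
No two vertices of $F$ have the same neighborhood, so $G^*$ is $F$-free.
The independent set $R$ meets at most one part of an induced complete multipartite subgraph, so $G^*\in\cG(s,r+1)$.

Let $p$ be large in terms of $k$, and let $\eps$ be small in terms of $p$ and $M$.
Apply Lemma~\ref{lem:duality} in $G^*$ to the singletons of $T$.
The first outcome gives $Z$.
So suppose that $T$ carries an $(\eps,M,R)$-diffuse distribution.
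By (D2), each set $N_G(z)$ with $z\in I$ has probability at most $\eps$.

For every pair $x,y\in T$ with a common neighbor in $I$, fix one such neighbor $z_{xy}$.
Draw $p$ independent samples.
With positive probability they are distinct, they contain no $K_{r+1}$ of $G$, and for any two samples $x,y$ the vertex $z_{xy}$, if defined, is adjacent to no third sample.
As $\alpha_\Gamma(T)\leq k$, Ramsey's theorem gives $2g$ samples that form an independent set in $G$ and a clique in $\Gamma$.
With the vertices $z_{xy}$, they yield an induced proper subdivision of $K_{g,g}$ in $G$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:containers}
For all $k\geq1$ and $m\geq2$ there are a constant $c(k,m)$ and a polynomial-time algorithm that, given $G\in\cG(s,r)$, lists a family $\cX_{k,m}$ with the following property.
For every independent set $I$ of $G$, and every set $X$ that is $(k,m+g)$-simple in $\Gamma=G^I$ with anchor set $A$, there is $\widehat X\in\cX_{k,m}$ such that:
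\begin{enumerate}[label=(C\arabic*),nosep]
\item $X\subseteq\widehat X$ and $\alpha_\Gamma(\widehat X\setminus\Lambda_m(A))\leq c(k,m)$;
\item $|\widehat X\cap I|\leq c(k,m)$ and $N_G[\widehat X\cap I]\subseteq\widehat X$.
\end{enumerate}
\end{lemma}
\noindent We call $\widehat X$ a \emph{container} of $X$.
\begin{proof}
Let $X_0$ be the union of the sets $\Com_G(A')$ over all $m$-element sets $A'\subseteq A$ that are independent in $\Gamma$.
Then $X_0\subseteq\Lambda_m(A)$.
Also $X_0\cap I=\emptyset$, because $m\geq2$ and the neighborhood of each vertex of $I$ is a clique of $\Gamma$.

Every vertex of $\Lambda_{m+g}(A)\setminus X_0$ is complete in $\Gamma$, and anticomplete in $G$, to some $g$-element subset of $A$ that is independent in $\Gamma$.
By Lemma~\ref{lem:completion}, the set $T=X\setminus X_0$ therefore satisfies $\alpha_\Gamma(T)\leq k+g\binom kg$.
Take $Z$ and $k'$ from Lemma~\ref{lem:dominate}, and take the family $\cU$ from Lemma~\ref{lem:cover} for $k'$.
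Some $U\in\cU$ contains $T\setminus N_G[Z]$. Put
\[
\widehat X=X_0\cup U\cup N_G[Z\cup(U\cap I)].
\]
The set $\widehat X\cap I=Z\cup(U\cap I)$ has bounded size, and the closed neighborhood of each of its vertices is a clique of $\Gamma$.
As $\alpha_\Gamma(U)\leq\alpha_G(U)$ is bounded, (C1) and (C2) hold for a suitable constant $c(k,m)$.

Let $\cX_{k,m}$ consist of all unions of a member of $\cU$, at most $k^m$ common neighborhoods of $m$-element sets in $G$, and at most $c(k,m)$ closed neighborhoods of vertices in $G$.
This family does not depend on $I$, and it contains $\widehat X$.
\end{proof}

\section{Excluding a single long claw}

\begin{theorem}\label{thm:single}
For fixed $s,r,t$, \MWIS{} can be solved in polynomial time in $(S_{t,t,t},K_{s\times r})$-free graphs.
\end{theorem}

In this section $d=1$.
We choose the constants in the order below, applying Lemmas~\ref{lem:packing}, \ref{lem:separation} and~\ref{lem:forget} to the class $\cG(s',r)$ from Lemma~\ref{lem:completion}.
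\begin{itemize}[nosep]
\item Let $m_0=g+2$, take $m$ from Lemma~\ref{lem:forget}, and put $M=m+g$ and $b=3t+11$.
\item Take $q,k_2$ from Lemma~\ref{lem:separation} for $b,M$, and take $k_1$ from Lemma~\ref{lem:packing} for $b,M,q$.
\item Put $k_0=2k_1+k_2+3m$ and $f(k)=c(k+1,m)+2c(k_1,m)+c(k_2,m)+3m$.
\item Take $\kappa$ from Lemma~\ref{lem:forget}.
\end{itemize}

\subsection{The algorithm}

Let $G$ be the input graph, with $n$ vertices.
Compute $\cX_{\kappa,2}$ and the families $\cX_{k,m}$ for $k\leq\max\{\kappa+1,k_1,k_2\}$.
Let $c^*$ be the largest of the corresponding constants in Lemma~\ref{lem:containers}.
Let $\cX$ consist of all sets obtained by taking a union of at most five members of these families and deleting at most $5c^*$ vertices.
For each $X\in\cX$ and each set $J$ of at most $\kappa$ vertices, run the algorithm of Theorem~\ref{thm:BMNP} on $G-X$ and $J\setminus X$.
Call the resulting decompositions \emph{stored}.

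We build families $\cP_0\subseteq\cP_1\subseteq\dots\subseteq\cP_n$ of independent sets, starting with $\cP_0=\{\emptyset\}$.
For $B\subseteq V(G)$, let $\best_i(B)$ be the heaviest of the sets $P\cap B$ with $P\in\cP_i$.
In round $i$ we do the following for every $X\in\cX$.
\begin{enumerate}
\item For every component $C$ of $G-X$, form a list of \emph{candidates}. It contains $\emptyset$, and it contains $C$ if $|C|=1$.
Each stored decomposition of a graph containing $C$ gives one more candidate.
To obtain it, restrict the decomposition to $C$, give each particle $B$ the value $\w(\best_{i-1}(B))$, and find an optimal selection by Lemma~\ref{lem:selection}.
The candidate is the union of the sets $\best_{i-1}(B)$ over the active particles $B$.
\item Take the heaviest candidate of each component, and add their union to $\cP_i$.
\end{enumerate}
The output is the heaviest member of $\cP_n$.

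By Lemma~\ref{lem:selection}, all candidates are independent.
The family $\cX$ and the number of stored decompositions are polynomial in $n$, and $|\cP_n|\leq n|\cX|+1$.
So the running time is polynomial.

\subsection{Proof of Theorem~\ref{thm:single}}

Let $I$ be the heaviest independent set of $G$, and let $\Gamma=G^I$.
Call a set $D$ \emph{closed} if $N_G(D)\cap I=\emptyset$.
Intersections of closed sets are closed.
If $D$ is closed, then $N_\Gamma(D)=N_G(D)$, since a new edge with an end in $D$ comes from a vertex of $I\cap D$.
Moreover, $I\cap D$ is the heaviest independent subset of $D$, since in $I$ it can be exchanged for any other one.

A closed set $D$ is \emph{solved} if $P\cap D=I\cap D$ for some $P\in\cP_{|D|}$.
Let $\cR$ be the family of closed sets that are not solved.
By Lemma~\ref{lem:forget}, the next lemma implies that $V(G)$ is solved. This means that $I\in\cP_n$, and proves Theorem~\ref{thm:single}.

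\begin{lemma}
The family $\cR$ is shrinkable in $\Gamma$.
\end{lemma}
\begin{proof}
Consider $D,J,W,A,k$ as in the definition.
The empty set is solved, so we can pick $v\in D$.
Let $\widehat W\in\cX_{k+1,m}$ be a container of $W\cup\{v\}$, for the anchor set $A$, and let $\Gamma'=\Gamma-\widehat W$.

For every set $X$ that is $(k_1,M)$-simple in $\Gamma'$, fix an anchor set in $\Gamma'$ and a corresponding container $\widehat X\in\cX_{k_1,m}$.
For $G-(\widehat W\cup\widehat X)$ and $J$, the algorithm has computed a set $S_X$ of at most $b$ vertices and stored a decomposition $\mathcal D_X$ of $G-(\widehat W\cup\widehat X\cup N_G[S_X])$.
Note that $S_X\subseteq V(\Gamma')\setminus X$.

\begin{claim}\label{clm:two}
There are two such sets $X_1,X_2$, possibly equal, and a set $Y$ that is $(k_2,M)$-simple in $\Gamma'$, such that no component of $G-(\widehat W\cup Y)$ meets both $N_G[S_{X_1}]$ and $N_G[S_{X_2}]$.
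\end{claim}
\begin{claimproof}
If some $S_X$ is empty, take $X_1=X_2=X$ and $Y=\emptyset$.
Otherwise the sets $S_X$ form a $b$-system in $\Gamma'$.
It has no $(k_1,M)$-simple hitting set, because each such set $X$ misses $S_X$.
By Lemma~\ref{lem:packing}, it has $q$ pairwise anticomplete members.
Lemma~\ref{lem:separation} gives two of them, $S_{X_1}$ and $S_{X_2}$, and a set $Y$ that avoids both and separates them in $\Gamma'$.
A component meeting both closed neighborhoods would give a path between them in $\Gamma'-Y$.
\end{claimproof}

Let $\widehat Y\in\cX_{k_2,m}$ be a container of $Y$, for an anchor set in $\Gamma'$, and put
\[
Z=\widehat W\cup\widehat X_1\cup\widehat X_2\cup\widehat Y.
\]
Consider a component $C$ of $G-Z$.
It is closed by (C2).
By Claim~\ref{clm:two}, it lies in the graph decomposed by $\mathcal D_{X_1}$ or in the one decomposed by $\mathcal D_{X_2}$.
Restrict such a decomposition to $C$, and define a selection as follows.
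\begin{itemize}
\item If an interface at $x$ contains a vertex $z\in I$, then $x$ selects the edge of this interface.
Then $\Del(x)\subseteq N_G(z)$ is a clique of $\Gamma$.
\item Otherwise, $x$ selects an edge whose interface at $x$ has the largest independence number in $\Gamma$, if $x$ has any edge.
If this number is at least $m$, then $\Del(x)$ is complete to $m$ vertices of $C$ that are pairwise nonadjacent in $\Gamma$.
If not, then $\alpha_\Gamma(\Del(x))<m$, as the interfaces at $x$ are pairwise complete.
\end{itemize}
In every case $\Del(x)$ is disjoint from $I$ and is $(m,m)$-simple with anchors in $C$.

Let $B$ be an active particle.
By Lemma~\ref{lem:selection}, $B$ is closed and $N_\Gamma(B)=N_G(B)$ is covered by $Z$ and at most three sets $\Del(x)$.
Let $A'$ consist of the anchors of these three sets and of $X_1,X_2,Y$.
Then $A'$ is disjoint from $W$ and $|A'|\leq k_0$, so (C1) gives (S3).
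Theorem~\ref{thm:BMNP} gives (S2), and $v\in D\setminus B$.
We are therefore done if $D\cap B$ is unsolved for some component $C$ and some active particle $B$.

Suppose that all these sets $D\cap B$ are solved. We show that then $D$ is solved, a contradiction.
Put $i=|D|$.
The set $N_\Gamma(D)$ is $(\kappa,g+2)$-simple, so it has a container $\widehat N\in\cX_{\kappa,2}$.
By (C2), the set $X=(\widehat N\cup Z)\setminus I$ belongs to $\cX$.
Since $D$ is closed, $N_G(D)\subseteq X$.
Hence $D\setminus X$ is a union of components of $G-X$, and it contains $I\cap D$.

Let $C'$ be one of these components; it is closed.
It suffices to show that its heaviest candidate in round $i$ is $I\cap C'$.
This is clear if $|C'|=1$.
Otherwise $C'$ avoids $Z$, because by (C2) the vertices of $Z\cap I$ are isolated in $G-X$.
So $C'$ lies in a component $C$ of $G-Z$.

Restrict the decomposition chosen for $C$ to $C'$, and keep the same selection.
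The active particles are now the sets $B\cap C'$, and they cover $I\cap C'$.
Each of them is closed and lies in the solved set $D\cap B$, which has at most $i-1$ vertices.
Therefore $\best_{i-1}(B\cap C')=I\cap B\cap C'$.
The optimal selection thus gives a candidate of weight at least $\w(I\cap C')$.
As $C'$ is closed, this candidate is $I\cap C'$, and no candidate is heavier.
So the set added to $\cP_i$ for $X$ agrees with $I$ on $D$.
\end{proof}

\section{Excluding a disjoint union of long claws}

As in~\cite{CR}, we reduce to a single long claw by deleting a hitting set. Here the hitting set has to be guessed through its container.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $F=dS_{t,t,t}$ and $r\geq2$.
Let $G\in\cG(s,r)$, and let $I$ be its heaviest independent set.
The vertex sets of the induced copies of $S_{t,t,t}$ in $G$ form a $(3t+1)$-system.
No $d$ of its members are pairwise anticomplete in $G$, and so none are in $G^I$.
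By Lemmas~\ref{lem:completion} and~\ref{lem:packing}, the system has a hitting set that is $(k,g+2)$-simple in $G^I$, for a constant $k$.
By Lemma~\ref{lem:containers}, some $X\in\cX_{k,2}$ has at most $c(k,2)$ vertices of $I$ and is such that $G-X$ is $S_{t,t,t}$-free.

Enumerate all $X\in\cX_{k,2}$ for which $G-X$ is $S_{t,t,t}$-free, and all independent sets $Z\subseteq X$ of size at most $c(k,2)$.
For each pair, solve \MWIS{} in $G-(X\cup N_G(Z))$ by Theorem~\ref{thm:single}, and add $Z$ to the result.
All sets obtained in this way are independent, and the right choice of $X$ together with $Z=X\cap I$ gives $I$.
Return the heaviest one.
\end{proof}

\section{Conclusion}

The polynomial-time solvability of \MWIS{} in all $F$-free graphs, for $F\in\cF$, remains open.
Theorem~\ref{thm:main} shows that a hereditary class of $F$-free graphs can be hard only if it contains all complete multipartite graphs.
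Our proof does not reach such classes: Lemma~\ref{lem:duality} uses the excluded multipartite graph, and Lemmas~\ref{lem:forget} and~\ref{lem:cover} proceed by induction on its number of parts.

The following question isolates one obstacle.
Lemma~\ref{lem:cover} implies that every graph in $\cG(s,r)$ has a polynomial \emph{clique--stable set separator} in the sense of~\cite{BLT}.
This is a polynomial-size family of vertex sets such that, for every clique and every independent set disjoint from it, some member contains the clique and avoids the independent set.
We do not know whether the same holds without the second excluded graph, even for paths.

\begin{problem}
Do $P_t$-free graphs have polynomial clique--stable set separators for every fixed $t$?
\end{problem}

The degree of our polynomial comes from repeated use of Ramsey's theorem and is very large.
Since the excluded graph $F$ alone is conjectured to suffice, it is natural to ask whether the dependence on $s$ and $r$ can be moved out of the exponent.

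\begin{problem}
For fixed $F\in\cF$, can \MWIS{} in $(F,K_{s\times r})$-free graphs be solved in time $h(s,r)\cdot n^{c}$, for some function $h$ and a constant $c$ depending only on $F$?
\end{problem}

\end{document}
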